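\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mt*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand\R{{\mathbb R}}
\newcommand\D{{\mathcal D}}
\newcommand\E{{\mathcal E}}
\newcommand\Lie{{\mathcal L}}
\newcommand\PP{{\mathcal P}}
\newcommand\dd{{\rm d}}
\newcommand\ad{{\rm ad}}
\newcommand\pr{{\rm pr}}
\newcommand\Isom{{\rm Isom}}

\begin{document}
\title{A classification of critical contact metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the variational problem of Chern and Hamilton on closed contact manifolds of dimension at least $5$. We prove that an associated metric is critical for the $L^2$-norm of the torsion if and only if either it is K-contact, or it is one of an explicit family of locally homogeneous metrics on a compact quotient of the unit tangent bundle of a real, complex, quaternionic or octonionic hyperbolic space. Furthermore, for an arbitrary contact form we compute the infimum of the energy in terms of the Lyapunov exponents of the Reeb flow, and we show that every critical metric attains it.
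\end{abstract}

\maketitle

\section{Introduction}

A contact form $\alpha$ on a closed manifold $M$ of dimension $2n+1$ has an infinite-dimensional space of associated Riemannian metrics. In order to single out the best ones, Chern and Hamilton \cite{CH} proposed in dimension $3$ to minimize the energy
$$
\E(g)=\frac14\int_M|\Lie_\xi g|^2\,\dd\mu\,,
$$
where $\xi$ is the Reeb vector field. The Euler--Lagrange equation in any dimension was found by Tanno \cite{Tanno}. The energy vanishes exactly on K-contact metrics, and in particular on Sasakian ones. The Chern--Hamilton problem asks which contact forms admit a critical metric, and the assertion that a minimizer always exists is known as the generalized Chern--Hamilton conjecture.

In dimension $3$ the problem was solved by Mitsumatsu, Peralta-Salas and Slobodeanu \cite{MPS} and by Hozoori \cite{Hozoori}: a critical metric exists if and only if $\alpha$ carries a Sasakian metric or its Reeb flow is an algebraic Anosov flow. Moreover, for Anosov Reeb flows in dimension $3$ the infimum of $\E$ is expressed in \cite{Hozoori} in terms of the entropy.

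In higher dimensions we are aware only of partial results. Critical metrics are K-contact when $\alpha$ is regular \cite{Blair1} or almost regular \cite{Ruk2}. By \cite{Deng} the second variation at a critical metric is non-negative. By \cite{Blair3} the standard contact metric on the unit tangent bundle of a closed Riemannian manifold is critical precisely when the base has constant curvature $1$ or $-1$.

In this paper we solve the problem in all the remaining dimensions. We denote by $T_1X$ the unit tangent bundle of a Riemannian manifold $X$.

\begin{mt*}
Let $(M,\alpha)$ be a closed connected contact manifold of dimension $2n+1\geq5$. An associated metric $g$ is critical for $\E$ if and only if one of the following holds:
\begin{itemize}
\item $g$ is K-contact;
\vspace{0.1cm}
\item up to a diffeomorphism, $M=\Gamma\backslash T_1X$, the form $\alpha$ is the Liouville form and $g$ is one of the metrics $g_c$ of Example $\ref{model}$. Here $X$ is a symmetric space of negative curvature and dimension $n+1$, and $\Gamma\subset\Isom(X)$ is a discrete co-compact subgroup acting freely on $T_1X$ $($see Theorems $\ref{form}$ and $\ref{metrics})$.
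\end{itemize}
\end{mt*}

Up to the action of the Reeb flow, there is just one metric $g_c$ when $X$ is a real hyperbolic space, and a one-parameter family of them in the other cases.

In dimension $3$ the torsion $S$, defined by $\Lie_\xi g=2g(S\,\cdot\,,\cdot)$, is at each point either zero or invertible on $\ker\alpha$. In higher dimensions it may have intermediate rank, and there are non-compact solutions of the Euler--Lagrange equation for which it does (Remark \ref{noncompact}). The main point of the proof is to exclude this on a closed manifold.

To do so we start from a splitting analogous to the one used by Andrada, Fino and Vezzoni to classify $5$-dimensional Sasakian Lie algebras \cite[\S3.2]{AFV}. They split the Lie algebra as $\ker\ad_\xi\oplus{\rm Im}\,\ad_\xi$ and use the fact that the first summand is a contact subalgebra acting on the second one. For a critical metric we split $TM=\ker S\oplus{\rm Im}\,S$. We show that $\ker S$ is integrable and acts on each of the other eigenbundles of $S$ by a flat partial connection. The trace of this action is a $1$-form which, by Stokes' theorem, forces $\ker S=\R\,\xi$ unless $S=0$ (Theorem \ref{dichotomy}). The idea of integrating powers of the curvature of a determinant bundle comes from the work of Benoist, Foulon and Labourie \cite{BFL} on Anosov flows. Once $\ker S=\R\,\xi$, the Reeb flow is Anosov with smooth invariant distributions, and we can apply their rigidity theorem.

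We also determine the infimum of the energy, whether it is attained or not. For every contact form on a closed manifold we prove that
$$
\inf\E=\int_M\big(\chi_1^2+\dots+\chi_{2n}^2\big)\,\dd\mu\,,
$$
where the $\chi_i$ are the Lyapunov exponents of the Reeb flow, and that all critical metrics are absolute minima (Theorem \ref{infimum}). This extends the formula of \cite{Hozoori} to all dimensions and to flows which are not Anosov.

As a consequence of the classification, the generalized Chern--Hamilton conjecture fails for a dense set of contact forms defining any given contact structure (Corollary \ref{dense}), and it fails for all contact forms on a torus (Corollary \ref{torus}). We also obtain a version of the theorem of \cite{Blair3} which applies to all the associated metrics on a unit tangent bundle (Corollary \ref{unit}).

\section{Preliminaries}

Manifolds are connected and all objects are of class $C^\infty$. Let $\alpha$ be a contact form on a manifold $M$ of dimension $2n+1\geq 3$ and let $\D=\ker\alpha$. The Reeb vector field $\xi$ is determined by $\alpha(\xi)=1$ and $\iota_\xi\dd\alpha=0$. Its flow $\varphi_t$ preserves $\alpha$.

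A Riemannian metric $g$ is \emph{associated} to $\alpha$ if there is a tensor $\Phi$ of type $(1,1)$ such that
$$
\alpha=g(\xi,\cdot)\,,\quad \Phi^2=-{\rm I}+\xi\otimes\alpha\,,\quad \dd\alpha(Y,Z)=2g(Y,\Phi Z)\,.
$$
All associated metrics have the same Riemannian measure $\mu$. It is given by a constant multiple of $\alpha\wedge(\dd\alpha)^n$, so it is preserved by $\varphi_t$.

Set $h=\frac12\Lie_\xi\Phi$. We call $S=h\Phi$ the \emph{torsion} of $g$. It is symmetric, $h=-S\Phi$, and the following identities hold, $\nabla$ being the Levi-Civita connection (see \cite{Blair}):
\begin{equation}\label{basic}
S\xi=0\,,\quad S\Phi=-\Phi S\,,\quad \nabla\xi=S-\Phi\,,\quad \nabla_\xi\Phi=0\,.
\end{equation}
In particular $\Lie_\xi g=2g(S\,\cdot\,,\cdot)$. The metric is \emph{K-contact} if $\xi$ is Killing, i.e. if $S=0$.

\begin{definition}
An associated metric on a closed contact manifold $(M,\alpha)$ is \emph{critical} if it is a critical point of
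$$
\E(g)=\int_M|S|^2\,\dd\mu
$$
on the space of metrics associated to $\alpha$.
\end{definition}

Since ${\rm Ric}_g(\xi,\xi)=2n-|S|^2$, these are also the critical points of the total Ricci curvature in the direction of $\xi$. By \cite{Tanno} (see also \cite[Chapter 10]{Blair}), $g$ is critical if and only if
\begin{equation}\label{EL}
\nabla_\xi h=2h\Phi\,.
\end{equation}

The Reeb flow on a closed manifold is \emph{Anosov} if there is an invariant splitting $\D=E^s\oplus E^u$ such that $\dd\varphi_t$ contracts $E^s$, and $\dd\varphi_{-t}$ contracts $E^u$, at a uniform exponential rate as $t\to+\infty$. We will use the following result.

\begin{theorem}[\cite{BFL}]\label{BFL}
Assume that the Reeb flow of a closed contact manifold $(M,\alpha)$ is Anosov and that $E^s$ and $E^u$ are of class $C^\infty$. Then there is a closed $1$-form $\theta$ with $1+\theta(\xi)>0$ such that, up to finite coverings, the flow of $\xi/(1+\theta(\xi))$ is $C^\infty$-conjugate to the geodesic flow of a closed locally symmetric manifold of negative curvature.
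\end{theorem}

\section{Critical contact metrics}

In this section we obtain general results on critical metrics, valid in any dimension. The word \emph{invariant} refers to the Reeb flow unless another group is specified. For an eigenvalue $\lambda$ of $S$ we denote by $V_\lambda\subset TM$ the eigenspace and by $\pr_\lambda$ the orthogonal projection onto it. Thus $\xi\in V_0=\ker S$.

\begin{lemma}\label{flow}
Equation \eqref{EL} is equivalent to $\Lie_\xi S=0$. If $M$ is closed and $g$ is critical, then
\begin{equation}\label{pullback}
\varphi_t^*g=g(e^{2tS}\,\cdot\,,\cdot)\,.
\end{equation}
In this case the eigenvalues of $S$ are constant along the orbits, and
\begin{equation}\label{growth}
\dd\varphi_t(V_\lambda)=V_\lambda\,,\qquad |\dd\varphi_t(v)|=e^{\lambda t}|v|\quad\text{for } v\in V_\lambda,\ t\in\R\,.
\end{equation}
\end{lemma}

\begin{proof}
As $\nabla_\xi\Phi=0$, equation \eqref{EL} is equivalent to $\nabla_\xi S=2S\Phi$. On the other hand \eqref{basic} gives
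$$
\Lie_\xi S=\nabla_\xi S-[\nabla\xi,S]=\nabla_\xi S+[\Phi,S]=\nabla_\xi S-2S\Phi\,.
$$
If $S$ is invariant, then $g_t=\varphi_t^*g$ solves $\frac{\dd}{\dd t}g_t=2g_t(S\,\cdot\,,\cdot)$. This gives \eqref{pullback}, and \eqref{growth} follows.
\end{proof}

\begin{ex}\label{model}
Let $X$ be a symmetric space of negative curvature and dimension $n+1\geq3$, and let $-a^2$, with $a>0$, be the maximum of its sectional curvature. Put $q=0,1,3,7$ according to whether $X$ is a real, complex, quaternionic or octonionic hyperbolic space. For $v\in T_1X$ there is an orthogonal decomposition
$$
v^\perp=W_a(v)\oplus W_{2a}(v)\,,\qquad \dim W_{2a}(v)=q\,,
$$
such that the Jacobi operator $R(\cdot,v)v$ equals $-\lambda^2$ on $W_\lambda(v)$. These spaces are parallel along geodesics.

The Reeb flow of the Liouville form $\alpha$ on $T_1X$ is the geodesic flow. Identifying $\D_v$ with the space $v^\perp\oplus v^\perp$ of initial data of normal Jacobi fields, we have
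$$
\dd\alpha\big((u,u'),(w,w')\big)=\langle u',w\rangle-\langle u,w'\rangle\,.
$$
For $\lambda\in\{a,2a\}$ let
$$
V_{\pm\lambda}=\{(u,\pm\lambda u)\ |\ u\in W_\lambda(v)\}\,.
$$
The flow acts on $V_{\pm\lambda}$ as $e^{\pm\lambda t}$ times parallel transport. Given a pair $c=(c_a,c_{2a})$ of positive numbers, define $g_c$ by requiring that $\xi$ be a unit vector, that $\R\,\xi$ and the spaces $V_{\pm a},V_{\pm2a}$ be mutually orthogonal, and that
$$
|(u,\pm\lambda u)|^2_{g_c}=\lambda\,c_\lambda^{\pm1}\,|u|^2\,.
$$
If $q=0$ the parameter $c_{2a}$ plays no role. Since $\dd\alpha((u,\lambda u),(w,-\lambda w))=2\lambda\langle u,w\rangle$, and all the other pairings between these spaces vanish, $g_c$ is associated to $\alpha$. Its torsion equals $\pm\lambda$ on $V_{\pm\lambda}$, hence it is invariant.

Both $\alpha$ and $g_c$ are preserved by $\Isom(X)$. Therefore $g_c$ induces a critical metric on every closed manifold $M=\Gamma\backslash T_1X$ as in the Main Theorem, with energy $2a^2(n+3q)\,\mu(M)$. Note that $\varphi_t^*$ replaces $c_\lambda$ by $e^{2\lambda t}c_\lambda$.
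\end{ex}

For the rest of this section $M$ is closed and $g$ is critical.

\subsection{The eigenvalues of the torsion}

Suppose that on some open set $V_0$ and $V_\lambda$ are smooth subbundles, where $\lambda$ is a nowhere vanishing eigenvalue of multiplicity $m$. For a section $Z$ of $V_0$ we define
\begin{equation}\label{beta}
\beta_\lambda(Z)=\sum_{i=1}^m g([e_i,Z],e_i)=\frac12\sum_{i=1}^m(\Lie_Zg)(e_i,e_i)\,,
\end{equation}
where $\{e_1,\dots,e_m\}$ is a local orthonormal frame of $V_\lambda$. The second expression shows that $\beta_\lambda(Z)$ does not depend on the frame. The first one shows that it is tensorial in $Z$, because $g(Z,e_i)=0$. We regard $\beta_\lambda$ as a $1$-form by letting it vanish on ${\rm Im}\,S$. Observe that
\begin{equation}\label{betaxi}
\beta_\lambda(\xi)=m\lambda\,.
\end{equation}

\begin{prop}\label{constant}
The eigenvalues of $S$ and their multiplicities are constant on $M$. For each eigenvalue $\lambda\neq0$, the form $\beta_\lambda$ is a smooth invariant $1$-form on $M$.
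\end{prop}

\begin{proof}
The set of points where $S$ has the largest number of distinct eigenvalues is open and non-empty. Let $U$ be one of its connected components. On $U$ the distinct eigenvalues are smooth functions of constant multiplicity and the eigenspaces form smooth subbundles. Since $S\xi=0$, one of these functions is identically zero and the others vanish nowhere.

The characteristic polynomial of $S$ is constant on the closure of each orbit. Hence the closure of the orbit of a point of $U$ is a compact subset of $U$. In particular every continuous $1$-form on $U$ is bounded along each orbit.

Let $\lambda$ be a non-zero eigenvalue on $U$, of multiplicity $m$. The form $\dd\lambda$ is invariant. If $v\in V_\nu$ with $\nu\neq0$, then by \eqref{growth}
$$
|\dd\lambda(v)|=|\dd\lambda(\dd\varphi_t(v))|\leq Ce^{\nu t}
$$
for all $t\in\R$. Thus $\dd\lambda$ vanishes on ${\rm Im}\,S$.

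Now let $Z$ be a local section of $V_0$. As $V_0$ and $V_\lambda$ are invariant, $(\varphi_t^*\beta_\lambda)(Z)$ is obtained by replacing $g$ with $\varphi_t^*g$ in \eqref{beta}. By \eqref{pullback}, an orthonormal frame of $V_\lambda$ for this metric is $\{e^{-\lambda t}e_i\}$. Therefore
\begin{equation}\label{drift}
\begin{aligned}
(\varphi_t^*\beta_\lambda)(Z)&=\sum_{i=1}^m e^{2\lambda t}\,g\big([e^{-\lambda t}e_i,Z],e^{-\lambda t}e_i\big)\\
&=\beta_\lambda(Z)+m\,t\,\dd\lambda(Z)\,.
\end{aligned}
\end{equation}
At each point the left-hand side is a bounded function of $t$, since $|\dd\varphi_t(Z)|=|Z|$. It follows that $\dd\lambda(Z)=0$.

We have shown that all the eigenvalues are constant on $U$. By continuity they are still distinct on the closure of $U$, so $U$ is closed and $U=M$. Finally, \eqref{drift} and the invariance of ${\rm Im}\,S$ give $\varphi_t^*\beta_\lambda=\beta_\lambda$.
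\end{proof}

\begin{cor}\label{splitting}
There is an orthogonal decomposition into smooth invariant subbundles
$$
TM=\ker S\oplus{\rm Im}\,S\,,\qquad {\rm Im}\,S=\bigoplus_{\lambda\neq0}V_\lambda\,.
$$
\end{cor}

\subsection{The kernel of the torsion}

The first two items below are the counterpart of the bracket relations between $\ker\ad_\xi$ and ${\rm Im}\,\ad_\xi$ proved in \cite[\S3.2]{AFV}. We use the same symbol for a subbundle and for its space of local sections.

\begin{prop}\label{kernel}
Let $\lambda\neq0$ be an eigenvalue of $S$. Then
\begin{enumerate}
\item[1.] $[V_0,V_0]\subset V_0\,;$
\vspace{0.1cm}
\item[2.] $[V_0,V_\lambda]\subset V_0\oplus V_\lambda\,;$
\vspace{0.1cm}
\item[3.] $\iota_Z\,\dd\beta_\lambda=0$ for every $Z\in V_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu$ and $\kappa$ be eigenvalues with $\kappa\neq0$ and $\kappa\neq\nu$. The map
$$
B\colon V_0\times V_\nu\to V_\kappa\,,\qquad B(Z,Y)=\pr_\kappa[Z,Y]
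$$
is tensorial and invariant. It is bounded because $M$ is compact, so \eqref{growth} gives
$$
e^{\kappa t}|B(Z,Y)|=|B(\dd\varphi_t(Z),\dd\varphi_t(Y))|\leq Ce^{\nu t}|Z|\,|Y|
$$
for all $t\in\R$. Hence $B=0$. The choices $\nu=0$ and $\nu=\lambda$ give the first two items.

For sections $Z$ of $V_0$ and $Y$ of $V_\lambda$ put $D_ZY=\pr_\lambda[Z,Y]$. This is a connection on $V_\lambda$ along the leaves of $V_0$. By the first two items
$$
D_ZD_{Z'}Y=\pr_\lambda[Z,[Z',Y]]\,,
$$
and the Jacobi identity becomes
$$
D_ZD_{Z'}-D_{Z'}D_Z-D_{[Z,Z']}=0\,.
$$
By \eqref{beta}, the connection matrix of $D$ in an orthonormal frame has trace $-\beta_\lambda$. Taking the trace of the last equation we get
$$
\dd\beta_\lambda(Z,Z')=Z(\beta_\lambda(Z'))-Z'(\beta_\lambda(Z))-\beta_\lambda([Z,Z'])=0
$$
for all sections $Z,Z'$ of $V_0$.

It remains to consider $Z\in V_0$ and $Y\in V_\nu$ with $\nu\neq0$. The form $\dd\beta_\lambda$ is invariant and bounded, so $|\dd\beta_\lambda(Z,Y)|\leq Ce^{\nu t}|Z|\,|Y|$ for all $t\in\R$. Thus $\dd\beta_\lambda(Z,Y)=0$.
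\end{proof}

We will combine this with a standard consequence of Stokes' theorem, which holds for any contact form on a closed manifold.

\begin{lemma}\label{stokes}
If $\beta$ is an invariant $1$-form with $\beta(\xi)=1$, then
$$
\int_M\alpha\wedge(\dd\beta)^n=\int_M\alpha\wedge(\dd\alpha)^n\neq0\,.
$$
\end{lemma}

\begin{proof}
By Cartan's formula $\iota_\xi\dd\beta=0$. Hence the form
$$
\Omega=(\beta-\alpha)\wedge\sum_{j=0}^{n-1}(\dd\beta)^j\wedge(\dd\alpha)^{n-1-j}
$$
satisfies $\iota_\xi\Omega=0$ and $\dd\Omega=(\dd\beta)^n-(\dd\alpha)^n$. The form $\dd\alpha\wedge\Omega$ has top degree and is annihilated by $\iota_\xi$, so it vanishes. Therefore $\int_M\alpha\wedge\dd\Omega=\int_M\dd\alpha\wedge\Omega=0$.
\end{proof}

\begin{theorem}\label{dichotomy}
Let $g$ be a critical metric on a closed contact manifold. Then either $g$ is K-contact, or $\ker S=\R\,\xi$ at every point. In the second case the Reeb flow is Anosov, and its stable and unstable distributions are of class $C^\infty$.
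\end{theorem}

\begin{proof}
Assume that $S$ is not identically zero. By Proposition \ref{constant} it has a constant eigenvalue $\lambda\neq0$, of multiplicity $m$ say. By \eqref{betaxi}, Lemma \ref{stokes} applies to $\beta=\beta_\lambda/(m\lambda)$. So there is a point where $(\dd\beta)^n\neq0$, and there the kernel of $\dd\beta$ is $1$-dimensional. By Proposition \ref{kernel} this kernel contains $V_0$. Since $V_0$ has constant rank, $V_0=\R\,\xi$ everywhere.

Consequently $\D$ is the sum of the smooth invariant subbundles
$$
E^s=\bigoplus_{\lambda<0}V_\lambda\,,\qquad E^u=\bigoplus_{\lambda>0}V_\lambda\,,
$$
and the flow is Anosov by \eqref{growth}.
\end{proof}

\begin{rem}\label{noncompact}
Theorem \ref{dichotomy} is not a local consequence of \eqref{EL}. Let $(M_1,\alpha_1,g_1)$ be as in Example \ref{model} and consider on $M_1\times\R^2$
$$
\alpha=\alpha_1+x\,\dd y-y\,\dd x\,,\qquad g=\alpha\otimes\alpha+(g_1-\alpha_1\otimes\alpha_1)+\dd x^2+\dd y^2\,.
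$$
Then $g$ is associated to $\alpha$, the Reeb vector field is that of $\alpha_1$, and $\Lie_\xi S=0$. Here $S\neq0$, while $\ker S$ has rank $3$.
\end{rem}

\section{Critical metrics with non-zero torsion}

In this section $M$ is closed of dimension $2n+1\geq5$, and $g$ is a critical metric which is not K-contact. We identify first the contact form and then the metric.

\subsection{The contact form}

Theorem \ref{BFL} describes the Reeb flow only up to a time change and a finite covering. For a critical metric both can be removed.

\begin{theorem}\label{form}
There are a symmetric space $X$ of negative curvature and dimension $n+1$, a discrete co-compact subgroup $\Gamma\subset\Isom(X)$ acting freely on $T_1X$, and a diffeomorphism $M\to\Gamma\backslash T_1X$ which carries $\alpha$ to the Liouville form.
\end{theorem}

\begin{proof}
If $N$ is a Riemannian manifold of dimension $n+1\geq3$, the fibres of $T_1N\to N$ are simply connected. Hence $\pi_1(T_1N)=\pi_1(N)$, and every covering of $T_1N$ is the unit tangent bundle of a covering of $N$. By Theorems \ref{dichotomy} and \ref{BFL} we may then identify a finite covering of $M$ with $T_1N$, where $N=\Gamma_0\backslash X$ is closed, locally symmetric and negatively curved, in such a way that the geodesic flow $\psi_t$ is generated by
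$$
Y=\frac{\xi}{1+\theta(\xi)}
$$
for a closed $1$-form $\theta$. We keep the same notation for the objects lifted to the covering.

We claim that $\theta$ is exact. Let $\gamma$ be the periodic orbit corresponding to a closed geodesic of length $\ell$, and let $T$ be the time that $\varphi_t$ takes to run through it. Then
$$
\ell=T+\int_\gamma\theta\,.
$$
The linearized return map of $\gamma$ does not depend on the parametrization of the flow. We compute the product of the moduli of its eigenvalues outside the unit circle, once with $\varphi_t$ and once with $\psi_t$. By \eqref{growth} and Example \ref{model} we find $e^{\Lambda T}=e^{\Lambda_0\ell}$, where
$$
\Lambda=\sum_{\lambda>0}\lambda\dim V_\lambda\,,\qquad\Lambda_0=a(n+q)
$$
are positive constants. Thus
$$
\int_\gamma\theta=\Big(1-\frac{\Lambda_0}{\Lambda}\Big)\,\ell\,.
$$
Reversing the geodesic preserves $\ell$ and changes the sign of the class of $\gamma$ in $H_1(T_1N)=H_1(N)$. Hence $\int_\gamma\theta=0$. Every non-trivial free homotopy class of loops in $N$ contains a closed geodesic, so all the periods of $\theta$ vanish and $\theta=\dd u$.

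We now have $\varphi_t(x)=\psi_{s}(x)$ with $s=t+u(\varphi_t(x))-u(x)$. Therefore the map $F(x)=\psi_{-u(x)}(x)$ satisfies
$$
F\circ\varphi_t=\psi_t\circ F\,.
$$
Its differential at $x$ sends $\xi$ to $Y$, and modulo $\R\,Y$ it agrees with the differential of the diffeomorphism $\psi_r$, $r=-u(x)$. So $F$ is a local diffeomorphism. Being homotopic to the identity, it is a diffeomorphism of $T_1N$. A contact form with Anosov Reeb flow is determined by this flow, since its kernel is $E^s\oplus E^u$. Hence $F$ carries $\alpha$ to the Liouville form.

We may thus identify the universal covering of $(M,\alpha)$ with $T_1X$ endowed with the Liouville form, so that $\varphi_t$ is the geodesic flow. The group $\Gamma$ of deck transformations commutes with $\varphi_t$ and contains $\Gamma_0\subset\Isom(X)$ with finite index. Passing to a subgroup of finite index, we assume that $\Gamma_0$ is normal in $\Gamma$. It remains to prove that every $\sigma\in\Gamma$ is induced by an isometry of $X$.

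Since $\dim X\geq3$, by Mostow's theorem \cite{Mostow} every automorphism of $\Gamma_0$ is the conjugation by an isometry of $X$. Hence there is $k\in\Isom(X)$ such that $f=k^{-1}\sigma$ commutes with $\Gamma_0$. As $\Gamma_0$ is co-compact, $f$ moves the points of $T_1X$ by a bounded distance. It also commutes with the flow, so the geodesics determined by $v$ and $f(v)$ stay at bounded distance for all times. The curvature being negative, we get
$$
f(v)=\varphi_{\tau(v)}(v)
$$
for a unique continuous function $\tau$. This function is invariant under $\Gamma_0$ and under the flow. The geodesic flow of $\Gamma_0\backslash X$ has a dense orbit, so $\tau$ is constant and $\sigma=k\,\varphi_\tau$.

Choose $j\geq1$ with $\sigma^j\in\Gamma_0$. Then $\varphi_{j\tau}=k^{-j}\sigma^j$ is induced by an isometry, so it maps fibres of $T_1X\to X$ to fibres. The base points of $\varphi_{j\tau}(v)$ and $\varphi_{j\tau}(-v)$ are at distance $2j|\tau|$. Hence $\tau=0$ and $\sigma=k$.
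\end{proof}

\subsection{The metric}

\begin{theorem}\label{metrics}
Let $M=\Gamma\backslash T_1X$ be as in Theorem $\ref{form}$. The critical metrics associated to the Liouville form are exactly the metrics $g_c$ of Example $\ref{model}$.
\end{theorem}

\begin{proof}
We already know that the metrics $g_c$ are critical. Let $g$ be any critical metric. By \eqref{growth}, the eigenspace $V_\lambda$ of its torsion consists of the vectors $w$ for which $e^{-\lambda t}|\dd\varphi_t(w)|$ is bounded on $\R$. This condition does not depend on the metric. Hence the eigenspaces are those of Example \ref{model}, and in particular they are mutually orthogonal for $g$.

Fix $\lambda\in\{a,2a\}$ and lift $g$ to $T_1X$. We can write
$$
|(u,\lambda u)|_g^2=\lambda\,\langle P_vu,u\rangle\,,\qquad u\in W_\lambda(v)\,,
$$
where $P_v$ is a positive symmetric endomorphism of $W_\lambda(v)$. The field $P$ is $\Gamma$-invariant, and by \eqref{growth} it is parallel along geodesics.

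Let $G$ be the identity component of $\Isom(X)$. Fix $v\in T_1X$ and let $A\subset G$ be the one-parameter group of transvections along the geodesic determined by $v$. Since transvections induce parallel transport along this geodesic, the continuous map
$$
G\to{\rm End}(W_\lambda(v))\,,\qquad k\mapsto k^{-1}P_{kv}\,k
$$
is invariant under $\Gamma\cap G$ on the left and under $A$ on the right. The group $G$ is simple with trivial center, and $\Gamma\cap G$ is a lattice. By Moore's theorem \cite{Moore}, the closed non-compact subgroup $A$ acts ergodically on $(\Gamma\cap G)\backslash G$. So the map above is constant, i.e. $P$ is $G$-invariant.

In particular $P_v$ commutes with the stabilizer of $v$ in $G$. This stabilizer acts irreducibly on $W_a(v)$ and, if $q>0$, on $W_{2a}(v)$. Indeed, the representations which occur are those of ${\rm SO}(n)$ on $\R^n$, of ${\rm U}(r)$ on $\mathbb C^r$ and $\R$, of ${\rm Sp}(r){\rm Sp}(1)$ on $\mathbb H^r$ and $\R^3$, and of ${\rm Spin}(7)$ on $\R^8$ and $\R^7$. As $P_v$ is symmetric and $G$ is transitive on $T_1X$, we obtain $P=c_\lambda\,{\rm I}$ for a constant $c_\lambda>0$.

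Finally, by \eqref{basic} the tensor $\Phi$ maps $V_{-\lambda}$ isometrically onto $V_\lambda$. So the metric on $V_{-\lambda}$ is dual to the one on $V_\lambda$ under the pairing $\frac12\dd\alpha$. Therefore $g=g_c$.
\end{proof}

K-contact metrics have zero energy and hence are critical. Thus Theorems \ref{form} and \ref{metrics} complete the proof of the Main Theorem.

\subsection{Contact forms without critical metrics}

\begin{cor}\label{dense}
Let $\D$ be a co-oriented contact structure on a closed manifold of dimension at least $5$. Among the contact forms defining $\D$, those admitting no critical metric are dense in the $C^\infty$ topology.
\end{cor}

\begin{proof}
By Proposition \ref{constant} and \eqref{growth}, if a contact form has a critical metric, then all its Reeb orbits have the same Lyapunov exponents. Given such a form $\alpha$, we destroy this property by an arbitrarily small perturbation.

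If $M=\Gamma\backslash T_1X$ and $\alpha$ is the Liouville form, take two distinct periodic orbits. Multiply $\alpha$ by a function close to $1$ which equals $1+\varepsilon$ near the first orbit and $1$ near the second. The exponents of the first orbit are divided by $1+\varepsilon$, while those of the second do not change.

In the K-contact case the closure of the Reeb flow in the isometry group is a torus preserving $\alpha$. If $\xi'$ is close to $\xi$ and generates a circle in this torus, then $\alpha/\alpha(\xi')$ has Reeb vector field $\xi'$. So we may assume that the Reeb flow is periodic. The principal orbits then form a circle bundle $\pi\colon M_0\to B$ over a symplectic manifold. Let $u$ be a function with small compact support in $B$, equal to $\sum x_iy_i$ near the origin of a Darboux chart. The Reeb vector field of $\alpha/(1+\varepsilon\,u\circ\pi)$ projects, up to sign, to the Hamiltonian vector field of $\varepsilon u$. Hence the orbit over the origin has non-zero exponents, whereas the exponents vanish away from the support of $u\circ\pi$.
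\end{proof}

\begin{cor}\label{torus}
Let $M$ be a closed manifold of dimension $2n+1\geq5$ with a map of non-zero degree to the torus $T^{2n+1}$. Then no contact form on $M$ admits a critical metric.
\end{cor}

\begin{proof}
There are $2n+1$ classes in $H^1(M,\R)$ with non-zero product, and the same is true on every finite covering of $M$. This excludes the second case of the Main Theorem. Indeed, in that case $M$ is finitely covered by some $T_1N$, whose classes of degree one come from the $(n+1)$-dimensional manifold $N$.

The K-contact case is excluded by a known argument (see \cite{Ruk1}). If $\xi$ is Killing, every harmonic $1$-form $\theta$ is invariant, so $\theta(\xi)$ is constant. Since $\dd\theta=0$, Lemma \ref{stokes} forces $\theta(\xi)=0$. Hence the product of any $2n+1$ harmonic $1$-forms vanishes.
\end{proof}

Note that $T^{2n+1}$ does admit contact forms, by \cite{Bourgeois}.

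\begin{cor}\label{unit}
Let $N$ be a closed Riemannian manifold of dimension at least $3$ with infinite fundamental group. The Liouville form on $T_1N$ admits a critical metric if and only if $N$ is locally symmetric of negative curvature.
\end{cor}

\begin{proof}
One implication is Example \ref{model}. Conversely, let $g$ be critical. The universal covering $\widetilde N$ contains a minimizing line; let $v$ be a unit vector tangent to it. The base points of $\varphi_t(v)$ and $\varphi_t(-v)$ are at distance $2|t|$, and the projection $T_1\widetilde N\to\widetilde N$ is Lipschitz for the lift of $g$. So the flow is not isometric and $g$ is not K-contact.

By Theorem \ref{form}, the geodesic flow of a finite covering of $N$ is smoothly conjugate to that of a closed locally symmetric manifold of negative curvature. By \cite{BCG}, a closed Riemannian manifold of dimension at least $3$ whose geodesic flow is $C^1$-conjugate to that of such a manifold is isometric to it.
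\end{proof}

\section{The infimum of the energy}

In this section $\alpha$ is an arbitrary contact form on a closed manifold of dimension $2n+1\geq3$. Fix an associated metric and let $s_1(t,x)\geq\dots\geq s_{2n}(t,x)$ be the singular values of $\dd\varphi_t\colon\D_x\to\D_{\varphi_t(x)}$. By Oseledets' theorem \cite{Oseledets} the \emph{Lyapunov exponents}
$$
\chi_i(x)=\lim_{t\to+\infty}\frac1t\log s_i(t,x)
$$
exist for $\mu$-almost every $x$. They do not depend on the metric. We set
$$
L(\alpha)=\int_M\sum_{i=1}^{2n}\chi_i^2\,\dd\mu\,.
$$

The upper bound in the next theorem is obtained by taking centers of mass along pieces of orbits. This device was used by Bochi and Navas \cite{BN} for cocycles with zero exponents.

\begin{theorem}\label{infimum}
The infimum of $\E$ over the metrics associated to $\alpha$ equals $L(\alpha)$. An associated metric $g$ is critical if and only if $\E(g)=L(\alpha)$.
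\end{theorem}

\begin{proof}
The inner products on $\D_x$ form a simply connected symmetric space of non-positive curvature. We normalize its metric so that the geodesic $t\mapsto p(e^{2tB}\,\cdot\,,\cdot)$, where $B$ is $p$-symmetric, has squared speed ${\rm tr}\,B^2$. The inner products compatible with $\frac12\dd\alpha$ form a complete totally geodesic submanifold $\PP_x\cong{\rm Sp}(2n,\R)/{\rm U}(n)$, whose distance we denote by $\rho$. Associated metrics are the smooth sections of the bundle with fibres $\PP_x$, and the pull-back by $\dd\varphi_t$ is an isometry $\PP_{\varphi_t(x)}\to\PP_x$.

Given an associated metric $g$, consider the curve $p_x(t)=(\varphi_t^*g)|_{\D_x}$ in $\PP_x$. It satisfies
\begin{equation}\label{speed}
|p_x'(t)|=|S|(\varphi_t(x))\,,\qquad \rho\big(p_x(0),p_x(T)\big)^2=\sum_{i=1}^{2n}\big(\log s_i(T,x)\big)^2\,.
\end{equation}
In particular $\rho(p_x(0),p_x(T))\leq T\max|S|$, and by dominated convergence
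\begin{equation}\label{limit}
L(\alpha)=\lim_{T\to+\infty}\frac1{T^2}\int_M\rho\big(p_x(0),p_x(T)\big)^2\,\dd\mu(x)\,.
\end{equation}
By the Cauchy--Schwarz inequality
$$
\rho\big(p_x(0),p_x(T)\big)^2\leq T\int_0^T|S|^2(\varphi_t(x))\,\dd t\,.
$$
Integrating over $M$ and using the invariance of $\mu$, we get $L(\alpha)\leq\E(g)$. If $g$ is critical, each $p_x$ is a geodesic by \eqref{pullback}, so equality holds.

To approach the value $L(\alpha)$ in general, fix $g$ and $T>0$. Let $b_x(s)$ be the unique minimum point of the function
$$
\PP_x\to\R\,,\qquad b\mapsto\frac1{2T}\int_s^{s+T}\rho\big(b,p_x(t)\big)^2\,\dd t\,.
$$
Since $\PP_x$ is simply connected and non-positively curved, this function is smooth and its Hessian $H$ satisfies $H\geq{\rm I}$ (see \cite{Karcher}). The point $b_x(s)$ is characterized by
\begin{equation}\label{center}
\int_s^{s+T}\exp_{b_x(s)}^{-1}\big(p_x(t)\big)\,\dd t=0\,,
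\end{equation}
and it depends smoothly on $(x,s)$ by the implicit function theorem. Hence $x\mapsto b_x(0)$ defines an associated metric $g^T$. Centers of mass are preserved by isometries, so $(\varphi_s^*g^T)|_{\D_x}=b_x(s)$. By \eqref{speed} the torsion of $g^T$ has norm $|b_x'(0)|$ at $x$.

Differentiating \eqref{center} at $s=0$ and writing $b=b_x(0)$, we obtain
$$
H\big(b_x'(0)\big)=\frac1T\Big(\exp_b^{-1}\big(p_x(T)\big)-\exp_b^{-1}\big(p_x(0)\big)\Big)\,.
$$
In non-positive curvature $\exp_b^{-1}$ does not increase distances. Therefore
$$
|b_x'(0)|\leq\frac1T\,\rho\big(p_x(0),p_x(T)\big)\,,
$$
and \eqref{limit} gives $\limsup_{T\to+\infty}\E(g^T)\leq L(\alpha)$. Thus $\inf\E=L(\alpha)$. A metric attaining this value is a minimum, hence it is critical.
\end{proof}

Let $h_\mu$ be the entropy of $\varphi_1$ with respect to the probability measure $\mu/\mu(M)$. Since $\dd\varphi_t$ is symplectic on $\D$, we have $\chi_{2n+1-i}=-\chi_i$, and Pesin's formula \cite{Pesin} reads
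$$
h_\mu\,\mu(M)=\int_M(\chi_1+\dots+\chi_n)\,\dd\mu\,.
$$
Together with Theorem \ref{infimum} and the Cauchy--Schwarz inequality, this yields the following

\begin{cor}
Every associated metric satisfies $\E(g)\geq\frac2n\,h_\mu^2\,\mu(M)$. A contact form on a closed manifold admits associated metrics of arbitrarily small energy if and only if $h_\mu=0$.
\end{cor}

\begin{thebibliography}{99}

\bibitem{AFV} Andrada A., Fino A., Vezzoni L.: A class of Sasakian $5$-manifolds, \emph{Transform. Groups} {\bf 14} (2009), 493--512.

\bibitem{BFL} Benoist Y., Foulon P., Labourie F.: Flots d'Anosov \`a distributions stable et instable diff\'erentiables, \emph{J. Amer. Math. Soc.} {\bf 5} (1992), 33--74.

\bibitem{BCG} Besson G., Courtois G., Gallot S.: Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \emph{Geom. Funct. Anal.} {\bf 5} (1995), 731--799.

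\bibitem{Blair1} Blair D. E.: Critical associated metrics on contact manifolds, \emph{J. Austral. Math. Soc. Ser. A} {\bf 37} (1984), 82--88.

\bibitem{Blair3} Blair D. E.: Critical associated metrics on contact manifolds III, \emph{J. Austral. Math. Soc. Ser. A} {\bf 50} (1991), 189--196.

\bibitem{Blair} Blair D. E.: \emph{Riemannian Geometry of Contact and Symplectic Manifolds}, 2nd ed., Progress in Mathematics 203, Birkh\"auser (2010).

\bibitem{BN} Bochi J., Navas A.: A geometric path from zero Lyapunov exponents to rotation cocycles, \emph{Ergodic Theory Dynam. Systems} {\bf 35} (2015), 374--402.

\bibitem{Bourgeois} Bourgeois F.: Odd dimensional tori are contact manifolds, \emph{Int. Math. Res. Not.} (2002), no. 30, 1571--1574.

\bibitem{CH} Chern S. S., Hamilton R. S.: On Riemannian metrics adapted to three-dimensional contact manifolds, in \emph{Arbeitstagung Bonn 1984}, Lecture Notes in Math. 1111, Springer (1985), 279--308.

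\bibitem{Deng} Deng S.: The second variation of the Dirichlet energy on contact manifolds, \emph{Kodai Math. J.} {\bf 14} (1991), 470--476.

\bibitem{Hozoori} Hozoori S.: Anosov contact metrics, Dirichlet optimization and entropy, preprint (2023).

\bibitem{Karcher} Karcher H.: Riemannian center of mass and mollifier smoothing, \emph{Comm. Pure Appl. Math.} {\bf 30} (1977), 509--541.

\bibitem{MPS} Mitsumatsu Y., Peralta-Salas D., Slobodeanu R.: On the existence of critical compatible metrics on contact $3$-manifolds, arXiv:2311.15833.

\bibitem{Moore} Moore C. C.: Ergodicity of flows on homogeneous spaces, \emph{Amer. J. Math.} {\bf 88} (1966), 154--178.

\bibitem{Mostow} Mostow G. D.: \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies 78, Princeton University Press (1973).

\bibitem{Oseledets} Oseledets V. I.: A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems, \emph{Trans. Moscow Math. Soc.} {\bf 19} (1968), 197--231.

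\bibitem{Pesin} Pesin Ya. B.: Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} {\bf 32} (1977), no. 4, 55--114.

\bibitem{Ruk1} Rukimbira P.: Some remarks on R-contact flows, \emph{Ann. Global Anal. Geom.} {\bf 11} (1993), 165--171.

\bibitem{Ruk2} Rukimbira P.: Chern--Hamilton's conjecture and K-contactness, \emph{Houston J. Math.} {\bf 21} (1995), 709--718.

\bibitem{Tanno} Tanno S.: Variational problems on contact Riemannian manifolds, \emph{Trans. Amer. Math. Soc.} {\bf 314} (1989), 349--379.

\end{thebibliography}
\end{document}
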